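\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{T1}{Theorem 1}
\newtheorem*{C2}{Corollary 2}
\newtheorem*{T3}{Theorem 3}
\newtheorem*{C4}{Corollary 4}
\newtheorem*{T5}{Theorem 5}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\gr}{\mathrm{gr}\,}

\begin{document}
\title{Lifting Finite Subgroups of Lie Type\\ in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\small {\bf Abstract.} Let $G$ be a simple algebraic group over an algebraically closed field of characteristic $p>0$, and let $X(q)$ be a finite group of Lie type in the same characteristic. We show that every homomorphism $X(q)\to G$ extends to the algebraic group $X$ once $q$ exceeds an explicit bound, which is exponential in the rank of $G$ and independent of $p$. The image need not be $G$-completely reducible. We also show that an exponential bound cannot be avoided. As a consequence we obtain a tensor product theorem for arbitrary simple subgroups of $G$, and we deduce that, up to Frobenius twists, the semisimple subgroups of $G$ fall into finitely many algebraic families.}

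\section{Introduction}
Let $K$ be algebraically closed of characteristic $p>0$ and let $G$ be a simple algebraic group of rank $\ell$ over $K$. We attach to the simply connected cover of $G$ a module $V$ of dimension $n$. In the classical types other than $D_4$ this is the natural module. In the other types it is a Weyl module of fundamental high weight, with dimension as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|c|}
\hline
$G$ & $A_\ell$ & $B_\ell$ & $C_\ell$ & $D_\ell$, $\ell>4$ & $D_4$ & $G_2$ & $F_4$ & $E_6$ & $E_7$ & $E_8$\\
\hline
$n$ & $\ell+1$ & $2\ell+1$ & $2\ell$ & $2\ell$ & $28$ & $14$ & $26$ & $27$ & $56$ & $248$\\
\hline
\end{tabular}
\end{center}
A morphism from a simply connected semisimple group $Y$ to $G$ makes $V$ a $Y$-module. Call the morphism \emph{bounded} if $|\langle\mu,\alpha^\vee\rangle|\leq 2\cdot 30^n$ for all weights $\mu$ of this module and all roots $\alpha$ of $Y$.

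Let $X$ be a simply connected simple group over $K$, and write $\Fr$ for the standard $p$-power Frobenius map of any group split over $\mathbb F_p$. Up to conjugacy, a Steinberg endomorphism of $X$ has the form $F=\gamma\theta^a$. Here either $\theta=\Fr$ and $\gamma$ is a graph automorphism, possibly trivial, or else $\theta$ is a special isogeny with $\theta^2=\Fr$, $\gamma=1$ and $a$ is odd. Put $r=p$ in the first case and $r=\sqrt p$ in the second. We write $q=r^a=p^f$, and $X(q)$ for the fixed points of $F$. Thus all twisted groups are allowed, including those of Suzuki and Ree.

Our main result is the following.

\begin{T1} Suppose that
\[ q\geq 30^n\qquad\text{or}\qquad (p-1)f\geq 50n. \tag{$*$}\]
Let $\phi:X(q)\to G$ be a non-trivial homomorphism, with image $H$.
\begin{enumerate}
\item[(i)] The map $\phi$ extends to a morphism of algebraic groups $\psi:X\to G$.
\item[(ii)] One can take $\psi(x)=\Psi(\theta^{s_1}x,\dots,\theta^{s_m}x)$, where $0\leq s_1<\dots<s_m<a$ and $\Psi:X^m\to G$ is a bounded morphism with finite kernel. The assignment $\phi\mapsto(s_1,\dots,s_m,\Psi)$ commutes with conjugation by $G$. The groups $H$ and $\bar H:=\Psi(X^m)$ have the same centraliser, and lie in the same parabolic subgroups and the same Levi subgroups of $G$.
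\item[(iii)] Let $\sigma=\tau\Fr^b$, where $\tau$ is an automorphism of the algebraic group $G$ and $b\geq 1$. If $H\leq G_\sigma$ then $\bar H$ is $\sigma$-stable. If also $p^b$ is a power of $q$, then $\psi(X)$ is $\sigma$-stable.
\end{enumerate}
\end{T1}

Following Serre \cite{serre}, a subgroup of $G$ is \emph{$G$-cr} if each parabolic subgroup containing it has a Levi subgroup containing it. The point of Theorem 1 is that $H$ need not be $G$-cr and $p$ may be small.

The prototype is Steinberg's theorem that the irreducible $KX(q)$-modules extend to $X$ \cite{st63}. Seitz and Testerman \cite{sete} extended homomorphisms into other groups, under assumptions which either bound $p$ from below or keep $H$ out of the proper parabolic subgroups. For $G$ exceptional and $q$ above small explicit bounds, Liebeck and Seitz \cite{ls98} put $H$ inside a connected subgroup with the same invariant subspaces on the Lie algebra. They obtain a \emph{simple} overgroup of the same type under a lower bound on $p$ \cite[Thm 10]{ls98}. For $G=G_2$, Stewart \cite[Thm 2]{stewart} removed the condition on $p$ by finding all the complements in the parabolic subgroups. Theorem 1 does the same for every $G$, classical or exceptional, when $q$ is large. Together with the work of Larsen and Pink \cite{lp} it gives:

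\begin{C2} There is a constant $N$, depending only on $\ell$, with the following property. Every finite quasi-simple subgroup $H$ of $G$ of order greater than $N$ is the image of some $X(q)$ under a morphism $\psi:X\to G$. Moreover $\psi$ can be chosen so that $\psi(X)$ has the same centraliser as $H$, and is $G$-cr if and only if $H$ is.\end{C2}

We turn to connected subgroups. Describing the semisimple subgroups of the exceptional groups is the main problem of the survey \cite{lst}. The non-$G$-cr ones have been found case by case for $G_2$ \cite{stewart} and in good characteristic \cite{lt}, for instance. There are infinitely many classes of simple subgroups already in $G_2$, because of Frobenius twists. For $G$-cr subgroups in good characteristic the twists are controlled by the tensor product theorem of Liebeck and Seitz \cite{ls03}. The next result needs neither hypothesis; boundedness takes the place of their restrictedness condition.

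\begin{T3} Let $\psi:X\to G$ be a non-trivial morphism. There are integers $0\leq e_1<\dots<e_m$ and a bounded morphism $\Psi:X^m\to G$ with finite kernel such that
\[\psi(\Fr\, x)=\Psi(\Fr^{e_1}x,\dots,\Fr^{e_m}x)\qquad(x\in X).\]
The groups $\psi(X)$ and $\Psi(X^m)$ have the same centraliser, and lie in the same parabolic subgroups and the same Levi subgroups of $G$.\end{T3}

Let $Y=X_1^{m_1}\times\dots\times X_t^{m_t}$, where the $X_i$ are simple and not necessarily distinct. A \emph{twisted diagonal} subgroup of $Y$ is a product of subgroups of the form $\{(\Fr^{e_1}x,\dots,\Fr^{e_{m_i}}x):x\in X_i\}$, one for each $i$.

\begin{C4} Every connected semisimple subgroup of $G$ is the image of a twisted diagonal subgroup under a bounded morphism $Y\to G$, for some simply connected semisimple group $Y$ of rank at most $\ell$. The bounded morphisms from such groups $Y$ are parametrised by finitely many affine varieties.\end{C4}

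Finally, both conditions in $(*)$ have the right order of magnitude: the first for $p=3$, and the second for $f=1$.

\begin{T5} (i) Let $p=3$ and $a\geq 6$. Then $SL_{8a}(K)$ has a subgroup $PSL_2(3^a)$ which lies in no connected subgroup of type $A_1$.

(ii) Let $p\geq 5$. Then $SL_{p-1}(K)$ has a subgroup $PSL_2(p)$ which lies in no connected subgroup of type $A_1$.\end{T5}

So the least bound on $q$ which makes Theorem 1(i) true for $SL_n$ in all characteristics grows exponentially with $n$.

The proof of Theorem 1 avoids the non-abelian cohomology of unipotent radicals. The Frobenius twists in the composition factors of $V$ are indexed by a cycle of length $a$. We cut the cycle wherever the weights are light enough, and this presents $X(q)$ as the fixed points of an endomorphism of some $X^m$. We then show that $V$ extends uniquely to a module for $X^m$ with small weights, and that the extension respects the quadratic equations which define $G$.

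Three ideas are borrowed. Comparing rational and finite cohomology by congruences between weights on a Borel subgroup is the method of generic cohomology \cite{cpsk} (see \cite{av} for the twisted groups). Rotating the digits of a weight to exploit a gap occurs in \cite{pss}. Degenerating a Sylow subgroup to a Frobenius kernel goes back at least to \cite{ln}. The form of these ideas that we need is proved below.

\begin{remark} Theorem 1(i) holds for a connected reductive group if $(*)$ holds for each simple factor. Indeed $\phi$ lifts to the simply connected cover of the derived group, by \ref{steinberg}(ii), and one works factor by factor. By the statement about centralisers, commuting subgroups satisfying $(*)$ have commuting lifts. So products of groups of Lie type are covered too.\end{remark}

\begin{remark} We have not optimised the constants. For exceptional $G$ our bound on $q$ is far larger than those in \cite{ls98}, and there the gain is confined to small $p$. Also, Corollary 4 reduces the classification of semisimple subgroups to finitely many varieties, but does not list their orbits.\end{remark}

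\section{Preliminaries}

Fix the standard maximal torus $T$ and Borel subgroup $B=UT$ of $X$. The positive roots are those of $U$. Let $\Lambda$ be the weight lattice, $W$ the Weyl group and $w_0$ its longest element. We write $\theta$ and $\gamma$ also for the maps they induce on $\Lambda$. Throughout, $\Gamma=X(q)$. Modules are finite-dimensional, and modules for algebraic groups are rational.

Let $\|\cdot\|$ be the $W$-invariant Euclidean norm for which short roots have length $1$; if there is one root length, all roots count as short. Roots have length at most $\sqrt3$. A non-zero weight pairs non-trivially with the coroot of some short root, so it has length at least $1/2$. Let $\hgt$ be the linear form with $\hgt(\alpha)=\|\alpha\|$ for each simple root $\alpha$, and put
\[|\mu|=\max_{w\in W}\hgt(w\mu).\]
Then $|\cdot|$ is a norm, $|\lambda|=\hgt(\lambda)$ for $\lambda$ dominant, and $\|\mu\|\leq|\mu|$. Every weight $\mu$ of the irreducible module $L(\lambda)$ has $|\mu|\leq|\lambda|$. Each of $\|\cdot\|$, $\hgt$ and $|\cdot|$ is preserved by $\gamma$ and $-w_0$, and is multiplied by $r$ under $\theta$.

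A weight is \emph{$\theta$-restricted} if it is $p$-restricted and, when $\theta$ is special, it vanishes on the coroots of the long simple roots.

\begin{lemma}\label{steinberg} (i) Each irreducible $K\Gamma$-module is the restriction of $\bigotimes_{i=0}^{a-1}L(\lambda_i)\circ\theta^i$ for unique $\theta$-restricted weights $\lambda_i$. All these restrictions are irreducible.

(ii) If $q\geq45$ then $\Gamma$ is perfect with trivial Schur multiplier. Hence a homomorphism from $\Gamma$ to a semisimple group lifts uniquely to the simply connected cover.\end{lemma}
\begin{proof} See \cite{st63} for (i) and \cite[\S6.1]{gls} for (ii).\end{proof}

We call the $\lambda_i$ the \emph{digits} of the module, and extend them to all $i\in\mathbb Z$ by $\lambda_{i+a}=\gamma\lambda_i$. As $\gamma\theta^a$ is the identity on $\Gamma$, the tensor product in (i) may then be taken over any $a$ consecutive integers.

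The next estimate is familiar when $p$ is not small; compare \cite{jan97}.

\begin{lemma}\label{dim} Let $\lambda$ be $p$-restricted and $d=\dim L(\lambda)$. Then $|\lambda|\leq 4(d-1)$. If $p\geq5$ then $|\lambda|\leq d-1$.\end{lemma}
\begin{proof} Suppose first that the Lie algebra $\mathfrak u^-$ of the opposite of $U$ is generated by its simple root vectors. This holds unless $p=2$ and there are two root lengths, or $p=3$ and $X=G_2$. The module $L(\lambda)$ is generated under $\mathfrak u^-$ by a high weight vector \cite[II.3.15]{jantz}. So there is a chain of weights from $\lambda$ to $w_0\lambda$ whose steps are simple roots. Hence $2|\lambda|=\hgt(\lambda-w_0\lambda)\leq\sqrt3(d-1)$.

In the remaining cases let $\omega$ be a fundamental weight. Apply to $\omega$ the simple reflections in a reduced word for $w_0$, one at a time. This gives
\[2|\omega|=\sum_{\beta>0}\langle\omega,\beta^\vee\rangle\|\beta\|.\]
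Each non-zero term moves us to a new element of $W\omega$, so there are at most $\#W\omega-1$ such terms. By inspection of the coroots, each term is at most $4\sqrt2$ in types $B$, $C$ and $F$, and at most $2\sqrt3$ in type $G_2$. In all cases, then, $(p-1)|\omega|\leq4(\#W\omega-1)$.

Let $\omega_i$ $(i\in I)$ be the fundamental weights occurring in $\lambda$. The tuples $(w\omega_i)_{i\in I}$ correspond bijectively to the elements of $W\lambda$. Multiplying $w$ on the right by a simple reflection changes at most one entry of the tuple, and these moves connect all the tuples. So $\sum_{i\in I}(\#W\omega_i-1)\leq\#W\lambda-1\leq d-1$. Since $|\lambda|\leq(p-1)\sum_{i\in I}|\omega_i|$, the lemma follows.\end{proof}

We shall use the fact that a morphism from a simply connected semisimple group lifts uniquely through a central isogeny \cite[2.24]{bt}. The following lemma explains our choice of $V$.

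\begin{lemma}\label{quadrics} Let $G$ be simply connected. There is a $G$-submodule $Q$ of $V^*\otimes V^*$ or of $S^2(V^*)$ with the following property. If $Y$ is simply connected and semisimple, then any representation $Y\to GL(V)$ which stabilises $Q$ comes from a unique morphism $Y\to G$.\end{lemma}
\begin{proof} Uniqueness holds because $G$ acts on $V$ with finite kernel. When $V$ is the natural module, take $Q=0$ in type $A$, and otherwise take the line spanned by the invariant alternating or quadratic form. As $Y$ is connected and perfect, it maps into $SL(V)$, $Sp(V)$ or $SO(V)$, and this map lifts to $G$.

In the other cases the orbit of the high weight line is a flag variety $G/P\subset\mathbb P(V)$. It spans $\mathbb P(V)$ and is cut out by quadrics \cite[\S3.5]{bk}. Let $Q$ be the space of quadrics vanishing on it, so that $Y$ acts on $G/P$. Demazure \cite{dem} showed that the identity component of $\mathrm{Aut}(G/P)$ is the adjoint group of $G$, unless $(G,P)$ is $(C_\ell,P_1)$, $(B_\ell,P_\ell)$ or $(G_2,P_1)$. None of these occurs here. So we obtain a morphism from $Y$ to the adjoint group, and we lift it to $G$. The two resulting actions of $Y$ on $V$ agree on $G/P$. They therefore differ by scalars, and so are equal, since $Y$ is perfect.\end{proof}

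\section{Extending small modules}

In this section $q\geq45$. Let $S\subseteq\mathbb Z$ be non-empty with $S+a=S$. For $s\in S$ let $s^+$ be the next element of $S$. Define
\[\bar X=\{(x_s)_{s\in S}: x_s\in X,\ x_{s+a}=\gamma^{-1}x_s\},\qquad (\bar Fx)_{s^+}=\theta^{s^+-s}x_s.\]
Choose consecutive elements $s_1<\dots<s_m$ of $S$ representing its classes modulo $a$, and put $a_k=s_k^+-s_k$. The coordinates $x_{s_k}$ identify $\bar X$ with $X^m$. Since $\bar F^m$ acts as $F$ on each factor, $\bar F$ is a Steinberg endomorphism. Its group of fixed points is the image of
\[\iota:\Gamma\to\bar X;\qquad x\mapsto(\theta^sx)_{s\in S},\]
and we identify $\Gamma$ with this image.

Let $\bar T$, $\bar U$ and $\bar B$ be the products of copies of $T$, $U$ and $B$. On the character group $\Lambda^m$ of $\bar T$ we have
\[\bar F^*(\eta_1,\dots,\eta_m)=(\theta^{a_1}\eta_2,\dots,\theta^{a_{m-1}}\eta_m,\theta^{a_m}\gamma\eta_1).\]
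The characters which are trivial on $\bar T_{\bar F}$ form the lattice $\mathcal N=(\bar F^*-1)\Lambda^m$. For each positive root $\beta$ of $\bar X$ there are a positive root $\beta'$, a scalar $c\neq0$ and a power $q_\beta$ of $p$ with $\bar Fx_\beta(t)=x_{\beta'}(ct^{q_\beta})$. Then $\bar F^*\beta'=q_\beta\beta$.

A weight $\mu=(\mu_1,\dots,\mu_m)$ is \emph{$\kappa$-small} if $|\mu_k|\leq\kappa r^{a_k}$ for all $k$ and, when $p=2$, every $\mu_k$ lies in $\theta\Lambda$. This does not depend on the choice of $s_1$. A module is $\kappa$-small if all its weights are. Passing to the dual preserves $\kappa$, and taking tensor products adds the values of $\kappa$. Put
\[\delta=\frac1{10}\Bigl(1-\frac1r\Bigr),\qquad\varepsilon=\frac\delta4.\]

\begin{lemma}\label{weights} Let $\mu$ be $\delta$-small, and let $\beta$ be a positive root of $\bar X$.
\begin{enumerate}
\item[(i)] If $\xi=0$, or $\xi=p^i\beta$ with $1\leq p^i<q_\beta$, then $\xi-\mu$ is not a non-zero element of $\mathcal N$.
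\item[(ii)] The weight $\mu-q_\beta\beta$ is not a sum of positive roots, nor is it zero.
\end{enumerate}\end{lemma}
\begin{proof} Choose $s_1$ so that $\beta$ belongs to the last factor. Then $\hgt(q_\beta\beta)\geq r^{a_m}>\hgt(\mu_m)$, which gives (ii).

For (i), note first that a non-zero $\xi$ can be written as $\theta^j\beta_0$, where $0\leq j<a_m$ and $\beta_0$ is a root of $X$, which is short if $\theta$ is special. This is clear when $\theta=\Fr$. When $\theta$ is special it takes short roots to long roots, and long roots to $p$ times short roots. So $q_\beta\beta$ is the image of a short root under $\theta^{a_m}$ or $\theta^{a_m+1}$, and dividing by $p$ lowers the exponent by $2$. Note also that
\begin{equation}\label{div}\beta_0\notin\theta\Lambda\ \text{ if $p$ is odd},\qquad\beta_0\notin\theta^2\Lambda\ \text{ if }p=2.\end{equation}
When $\theta=\Fr$ this follows from $\langle\beta_0,\beta_0^\vee\rangle=2$. When $\theta$ is special and $p=2$, the short root $\beta_0$ pairs to $1$ with some coroot, while $\theta^2\Lambda=2\Lambda$. When $\theta$ is special and $p=3$, the non-zero elements of $\theta\Lambda$ have length at least $\sqrt3$.

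Suppose that $\xi-\mu=(\bar F^*-1)\eta$ with $\eta\neq0$. Then
\begin{equation}\label{eqs}\theta^{a_k}\eta_{k+1}=\eta_k-\mu_k\quad(k<m),\qquad\theta^{a_m}\gamma\eta_1-\xi=\eta_m-\mu_m.\end{equation}
The first equations give $\|\eta_{k+1}\|\leq\delta+r^{-a_k}\|\eta_k\|$. As $\delta<1/2$, the vanishing of $\eta_1$ would force $\eta=0$. So $y:=\|\eta_1\|\geq1/2$. Since $\delta+1/(10r)=1/10$, induction gives $\|\eta_m\|\leq1/10+r^{a_m-a}y$. The last equation now yields
\begin{equation}\label{est}r^{-a_m}\|\theta^{a_m}\gamma\eta_1-\xi\|\leq\frac1{10}+\frac yq\leq\frac y5+\frac y{45}=\frac{2y}9.\end{equation}
If $\xi=0$ the left side is $y$, a contradiction. Otherwise put $e=a_m-j\geq1$ and $z=\|\theta^e\gamma\eta_1-\beta_0\|$, so that the left side is $r^{-e}z$. If $z\neq0$ then $z\geq1/2$, and
\[r^ey\leq z+\sqrt3\leq(1+2\sqrt3)z<9z/2,\]
contrary to (\ref{est}). So $\beta_0=\theta^e\gamma\eta_1$, and $p=2$ by (\ref{div}). Now (\ref{eqs}) gives $\eta_1=\mu_1$ if $m=1$, and $\eta_1=\theta^{a_1}\eta_2+\mu_1$ if $m>1$. Either way $\eta_1\in\theta\Lambda$. Thus $\beta_0\in\theta^2\Lambda$, contradicting (\ref{div}).\end{proof}

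Write elements of $\bar U$ as $\prod x_\beta(t_\beta)$ in a fixed order. Then $R=K[\bar U]$ is the polynomial ring in the $t_\beta$, and we grade it by $\Lambda^m$ with $\deg t_\beta=\beta$. Let $\bar U_1$ be the scheme-theoretic kernel of $\bar F$ on $\bar U$. Its ideal $J$ is generated by the $\bar F^*t_\beta$, and also by the $t_\beta^{q_\beta}$. Let $R_0$ be the span of the monomials in which each $t_\beta$ has exponent less than $q_\beta$, so that $R=R_0\oplus J$. By \ref{weights}(ii), $J$ has no non-zero homogeneous element of $\delta$-small degree.

Let $I$ be the ideal of functions vanishing on the finite group $\bar U_{\bar F}$. Put $h(\mu)=\sum_k\hgt(\mu_k)$. The \emph{leading form} of a polynomial is the sum of those of its homogeneous components whose degrees maximise $h$.

\begin{lemma}\label{initial} The leading forms of the elements of $I$ lie in $J$, and $R=R_0\oplus I$. The same holds for $\bar U\times\bar U$ with the endomorphism $\bar F\times\bar F$.\end{lemma}
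\begin{proof} Let $\gr I$ be the ideal spanned by these leading forms. We have $\bar F^*t_\beta-t_\beta\in I$, and $\bar F^*t_\beta$ is homogeneous of degree $\bar F^*\beta$, where $h(\bar F^*\beta)>h(\beta)$. So $J\subseteq\gr I$. By the order formula for $\bar U_{\bar F}$ \cite[\S11]{st68},
\[\dim R/\gr I=\dim R/I=|\bar U_{\bar F}|=\prod_{\beta>0}q_\beta=\dim R/J.\]
Hence $\gr I=J$, and the graded complement $R_0$ to $J$ is also a complement to $I$. The argument for $\bar U\times\bar U$ is identical.\end{proof}

\begin{lemma}\label{sub} Every $\Gamma$-submodule of a $(\delta/2)$-small $\bar X$-module is an $\bar X$-submodule. Every $\Gamma$-homomorphism between two such modules is an $\bar X$-homomorphism.\end{lemma}
\begin{proof} Let $M$ be $(\delta/2)$-small and let $M'$ be a $\Gamma$-submodule. By \ref{weights}(i) with $\xi=0$, distinct weights of $M$ remain distinct on $\bar T_{\bar F}$. So $M'$ is $\bar T$-stable. The action of $\bar U$ then defines a $\bar T$-equivariant morphism $\bar U\to\Hom(M',M/M')$, which vanishes on $\bar U_{\bar F}$. Its coordinates in a weight basis are homogeneous of $\delta$-small degree. They therefore lie in $R_0\cap I=0$. So $M'$ is $\bar B$-stable. As $\Gamma$ contains a representative of the longest element of the Weyl group, $M'$ is $\bar X$-stable. For the second statement, apply the first to the graph of the homomorphism.\end{proof}

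\begin{lemma}\label{h1} If $M$ is a $\delta$-small $\bar X$-module, then the restriction map $H^1(\bar X,M)\to H^1(\Gamma,M)$ is surjective.\end{lemma}
\begin{proof} Restriction gives an isomorphism $H^1(\bar X,M)\cong H^1(\bar B,M)$ \cite[II.4.7]{jantz}. Restriction from $\Gamma$ to $\bar B_{\bar F}$ is injective on cohomology, as the index is prime to $p$. So it suffices to extend to $\bar B$ each class in $H^1(\bar B_{\bar F},M)$. Such a class contains a cocycle $c$ vanishing on the $p'$-group $\bar T_{\bar F}$, and the restriction of $c$ to $\bar U_{\bar F}$ is then $\bar T_{\bar F}$-equivariant. We shall extend this restriction to a $\bar T$-equivariant cocycle $c_0$ on $\bar U$. Then $ut\mapsto c_0(u)$ is the required cocycle on $\bar B$.

Say that a morphism from $\bar U$ or $\bar U\times\bar U$ to $M$ has \emph{excess} $\eta$ if, for each $\mu$, its component in the weight space $M_\mu$ is homogeneous of degree $\eta+\mu$. Excess $0$ means $\bar T$-equivariance. The differential
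\[(dg)(u,v)=g(u)+u\,g(v)-g(uv)\]
preserves excess. By \ref{initial}, $c$ is given on $\bar U_{\bar F}$ by a unique element $\tilde c$ of $R_0\otimes M$. By uniqueness $\tilde c$ is $\bar T_{\bar F}$-equivariant. So $\tilde c=\sum_{\eta\in\mathcal N}c_\eta$, with $c_\eta\in R_0\otimes M$ of excess $\eta$.

Suppose $\tilde c\neq0$, and choose $\eta$ with $c_\eta\neq0$ and $h(\eta)$ maximal. We claim that $\eta=0$ and $dc_0=0$. The map $d\tilde c$ vanishes on $\bar U_{\bar F}\times\bar U_{\bar F}$. Apply \ref{initial} to its coordinates in a weight basis. Since the ideal of $\bar U_1\times\bar U_1$ is graded, we find that $dc_\eta$ vanishes on this group scheme.

Let $g$ be a non-zero component of $c_\eta$ in a weight space $M_\mu$, with $h(\mu)$ as small as possible. As $\bar U$ raises weights, the $M_\mu$-component of $dc_\eta$ is $g(u)+g(v)-g(uv)$. So $g$ is a homomorphism from $\bar U_1$ to the additive group of $M_\mu$. It is non-zero, since $R_0\cap J=0$. Now $\bar U_1$ is the product of its intersections with the root subgroups. So $g$ is non-zero on one of these, where it is an additive polynomial in $t_\beta$ of degree less than $q_\beta$. Hence $\eta+\mu=p^i\beta$ with $p^i<q_\beta$, and \ref{weights}(i) gives $\eta=0$. The coordinates of $dc_0$ now have $\delta$-small degrees and lie in the ideal of $\bar U_1\times\bar U_1$. By \ref{weights}(ii) they vanish, which proves the claim.

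Thus $c_0$ is a $\bar T$-equivariant cocycle on $\bar U$. The difference $\tilde c-c_0$ again represents a $\bar T_{\bar F}$-equivariant cocycle on $\bar U_{\bar F}$, and it has no component of excess $0$. By the claim it is zero.\end{proof}

\begin{prop}\label{extend} Let $M$ be a $K\Gamma$-module whose composition factors are the restrictions of $\varepsilon$-small $\bar X$-modules $L_1,\dots,L_t$. Then the action of $\Gamma$ extends uniquely to an $\varepsilon$-small $\bar X$-module structure on $M$. The resulting module has a filtration with factors $L_1,\dots,L_t$.\end{prop}
\begin{proof} Uniqueness is \ref{sub}. For existence use induction on $t$. We may assume that $M$ is an extension of the $\Gamma$-module $L_t$ by a submodule $M'$ which has already been extended. The class of $M$ lies in $H^1(\Gamma,\Hom(L_t,M'))$, and $\Hom(L_t,M')$ is $2\varepsilon$-small. By \ref{h1}, the class comes from an extension of $\bar X$-modules.\end{proof}

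\section{Cutting the cycle of digits: proof of Theorem 1}

Condition $(*)$ implies $q\geq45$. By \ref{steinberg}(ii) we may assume that $G$ is simply connected, so that $\phi$ makes $V$ a $K\Gamma$-module. For $s\in\mathbb Z$ let $c_s$ be the largest value of $|\lambda_s|$, where $\lambda_s$ is the $s$th digit of a composition factor of $V$. Define
\[w_s=\sum_{j\geq1}r^{-j}c_{s-j},\qquad\text{so that}\qquad rw_{s+1}=w_s+c_s.\]
Both sequences have period $a$. Call $s$ a \emph{gap} if $w_s\leq\varepsilon$ and, when $p=2$, also $c_s=0$. In the next lemma, sums and products are over $s$ modulo $a$.

\begin{lemma}\label{count} (i) We have $\prod(1+200c_s)<30^n$. If $p\geq5$ then $\sum c_s\leq n$.

(ii) Suppose $w_s\leq1/200$. If $p$ is odd then $s$ is a gap. If $p=2$ then $s-1$ is a gap.

(iii) There is at least one gap.\end{lemma}
\begin{proof} (i) For each $s$ with $c_s\neq0$, choose a composition factor attaining $c_s$, and let $d_s\geq2$ be the dimension of its tensor factor $L(\lambda_s)$. A product of integers which are at least $2$ is at least their sum, so $\sum d_s\leq n$. By \ref{dim} we have $1+200c_s\leq1+800(d_s-1)<30^{d_s}$, and $c_s<d_s$ if $p\geq5$.

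(ii) If $p$ is odd then $\varepsilon>1/200$. If $p=2$ then $w_{s-1}+c_{s-1}\leq r/200\leq\varepsilon$, for both $r=2$ and $r=\sqrt2$. This forces $c_{s-1}=0$, since non-zero weights have norm at least $1/2$.

(iii) Suppose there is no gap. Then $w_s>1/200$ for all $s$, and
\[q=\prod\frac{rw_{s+1}}{w_s}=\prod\Bigl(1+\frac{c_s}{w_s}\Bigr)<30^n.\]
For $p\leq3$ this contradicts both alternatives in $(*)$. For $p\geq5$ we also have $w_s>\varepsilon\geq1/50$ for all $s$. So $a/50<\sum w_s=\sum c_s/(p-1)\leq n/(p-1)$, and the second alternative fails as well.\end{proof}

From now on $S$ is the set of all gaps, and $\bar X$ is the corresponding group from \S3.

\begin{lemma}\label{block} For $s\in S$, the number $C=\sum_{s\leq i<s^+}r^{i-s}c_i$ satisfies $C\leq\varepsilon r^{s^+-s}$ and $C\leq30^n$.\end{lemma}
\begin{proof} Put $W_j=r^{j-s}w_j$, so that $W_{j+1}=W_j+r^{j-s}c_j$. Then $C\leq W_{s^+}\leq\varepsilon r^{s^+-s}$.

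Let $\Pi_j=\prod_{s\leq i<j}(1+200c_i)$. We show by induction that $W_j\leq\Pi_j$ for $s\leq j\leq s^+$; the second bound then follows from \ref{count}(i). Certainly $W_s\leq1$. For the inductive step it is enough that $r^{j-s}\leq200\Pi_j$ when $s\leq j<s^+$. This is clear if $j=s$, and also if $p=2$ and $j=s+1$. In the other cases $w_j>1/200$ by \ref{count}(ii), as there is no gap strictly between $s$ and $s^+$. So $r^{j-s}=W_j/w_j\leq200\Pi_j$.\end{proof}

{\it Proof of Theorem 1:}

Let $0\leq s_1<\dots<s_m<a$ represent the gaps. A composition factor of $V$ with digits $\lambda_i$ is the restriction to $\Gamma$ of the $\bar X$-module
\begin{equation}\label{lift}\bigotimes_{k=1}^m\ \bigotimes_{s_k\leq i<s_k^+}L(\lambda_i)\circ\theta^{i-s_k},\end{equation}
where the $k$th factor of $\bar X$ acts on the $k$th outer tensor factor. This module is $\varepsilon$-small, by \ref{block} and because $\lambda_{s_k}=0$ when $p=2$. By \ref{extend}, $V$ has a unique $\varepsilon$-small $\bar X$-module structure extending the action of $\Gamma$.

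The modules $V^*\otimes V^*$ and $S^2(V^*)$ are then $(\delta/2)$-small. The subspace $Q$ of \ref{quadrics} is $\Gamma$-stable, so it is $\bar X$-stable by \ref{sub}. Hence the action of $\bar X$ comes from a morphism $\Psi:\bar X\to G$. The maps $\Psi\iota$ and $\phi$ agree on $V$, so they differ by a homomorphism into the centre of $G$. As $\Gamma$ is perfect, $\Psi\iota=\phi$. So
\[\psi(x)=\Psi(\theta^{s_1}x,\dots,\theta^{s_m}x)\]
extends $\phi$, which proves (i).

The weights of (\ref{lift}) have $|\mu_k|\leq30^n$ by \ref{block}. Since $|\langle\mu_k,\alpha^\vee\rangle|\leq2\|\mu_k\|$, the morphism $\Psi$ is bounded. It is the only morphism $\bar X\to G$ which extends $\phi$ and makes $V$ an $\varepsilon$-small module. Conjugating $\phi$ does not change $S$, so by this uniqueness it simply conjugates $\Psi$. In particular $C_G(H)=C_G(\bar H)$. Levi subgroups are centralisers of tori, so $H$ and $\bar H$ lie in the same ones. A parabolic subgroup is defined by a cocharacter, and is the stabiliser in $G$ of the filtration of $V$ given by that cocharacter. So by \ref{sub}, $H$ and $\bar H$ also lie in the same parabolic subgroups. Discarding the factors of $\bar X$ on which $\Psi$ is trivial makes the kernel finite and does not change $\psi$. This proves (ii).

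For (iii) we keep all the factors. The endomorphism $\sigma$ lifts to the simply connected cover, and $\sigma\phi=\phi$ still holds there by \ref{steinberg}(ii). Write $\Fr^b=\theta^{b'}$ on $X$. By our choice of $V$, the module $V\circ\tau$ is isomorphic to $V$ or $V^*$. So, as a $K\Gamma$-module, $V$ is isomorphic to the $b$th Frobenius twist of $V$ or of $V^*$. This twist moves the digits by $b'$ places. Hence $c_{s+b'}=c_s$ for all $s$, and $S+b'=S$. The shift $(\pi x)_s=x_{s+b'}$ is therefore an automorphism of $\bar X$. It preserves $\varepsilon$-smallness and satisfies $\pi\iota=\iota\theta^{b'}$.

On $K$-points, $\Fr^b\Psi\Fr^{-b}$ is the morphism obtained by raising the coefficients of $\Psi$ to the power $p^b$. It has the same weights on $V$ as $\Psi$. So $\Psi'=\tau\Fr^b\Psi\Fr^{-b}$ is a morphism $\bar X\to G$ for which $V$ is $\varepsilon$-small, and $\sigma\Psi=\Psi'\Fr^b$. Then
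\[\Psi'\pi\iota=\Psi'\Fr^b\iota=\sigma\phi=\phi,\]
and uniqueness gives $\Psi'\pi=\Psi$. Thus $\sigma\Psi=\Psi\pi^{-1}\Fr^b$, and $\bar H$ is $\sigma$-stable. If $p^b$ is a power of $q$ then $a$ divides $b'$, and $\pi^{-1}$ acts as $\gamma^{b'/a}$ on every factor. In that case $\sigma\psi=\psi\gamma^{b'/a}\Fr^b$, so $\psi(X)$ is $\sigma$-stable. This proves Theorem 1.

\medskip

{\it Proof of Corollary 2:}

We can embed $G$ in $GL_d(K)$ with $d$ bounded in terms of $\ell$. By \cite[Thm 0.2]{lp}, a finite subgroup of $GL_d(K)$ has a normal subgroup, of index bounded in terms of $d$, whose non-abelian composition factors are of Lie type in characteristic $p$. So if $N$ is large, $H/Z(H)$ is the simple quotient of some $X(q)$. The rank of $X$ is bounded in terms of $d$, as $H$ has a faithful module of dimension $d$. Increasing $N$, we may therefore assume that $q\geq30^n$. Then $H$ is a quotient of $X(q)$ by \ref{steinberg}(ii), and Theorem 1 applies. Since $H\leq\psi(X)\leq\bar H$, these three groups have the same centraliser, and the same parabolic and Levi overgroups. The corollary follows.

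\section{Semisimple subgroups: proof of Theorem 3 and Corollary 4}

{\it Proof of Theorem 3:}

Again we may assume that $G$ is simply connected. Regard $V$ as an $X$-module through $\psi\Fr$. For some $A$, the high weights of its composition factors have the form $\sum_{i=1}^Ap^i\lambda_i$ with the $\lambda_i$ restricted. Take $\theta=\Fr$ and $\gamma=1$, let $a>A$, and let $\phi$ be the restriction of $\psi\Fr$ to $\Gamma$. The composition factors remain irreducible for $\Gamma$, with digits $\lambda_i$ for $1\leq i\leq A$, and zero digits in the other positions modulo $a$. So $c_0=0$ and $w_0=\sum_{i=1}^Ap^ic_i/(q-1)$, where $c_1,\dots,c_A$ do not depend on $a$.

Choose $a$ so large that $(*)$ holds, that $0$ is a gap, and that the $X$-module $V$ is $\varepsilon$-small with respect to the set $S_0=a\mathbb Z$. Let $0=s_1<\dots<s_m<a$ and $\Psi$ be as in the proof of Theorem 1, and put
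\[\psi'(x)=\Psi(\Fr^{s_1}x,\dots,\Fr^{s_m}x).\]
By (\ref{lift}) and \ref{extend}, $V$ has the same weights under $\psi'$ as under $\psi\Fr$. The two morphisms agree on $\Gamma$. So \ref{sub}, applied with $S_0$, shows that they give the same action on $V$. Hence $\psi'=\psi\Fr$.

Now discard the factors on which $\Psi$ is trivial. The remaining assertions follow from Theorem 1(ii), since $\phi(\Gamma)\leq\psi(X)\leq\Psi(X^m)$.

\medskip

{\it Proof of Corollary 4:}

Let $H$ be connected and semisimple, with simple factors $H_1,\dots,H_t$. Apply Theorem 3 to the simply connected covers $X_i\to H_i$. We obtain bounded morphisms $\Psi_i:X_i^{m_i}\to G$, with images $\bar H_i$, such that $C_G(\bar H_i)=C_G(H_i)$. If $i\neq j$ then $H_j$ centralises $H_i$, and hence $\bar H_i$. So $\bar H_i\leq C_G(H_j)=C_G(\bar H_j)$. The $\Psi_i$ therefore combine to give a bounded morphism from $Y=\prod X_i^{m_i}$ to $G$. It has finite kernel, so $Y$ has rank at most $\ell$, and it maps a twisted diagonal subgroup onto $H$.

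There are finitely many such groups $Y$. Fix one, and let $\mathcal C\subset K[Y]$ be the span of the matrix coefficients of all modules whose weights obey the bound in the definition of a bounded morphism. On the big cell, these functions involve only finitely many characters of the torus and finitely many monomials in the root coordinates. So $\mathcal C$ is finite-dimensional. By \ref{quadrics}, the bounded morphisms $Y\to G$ correspond to the elements of $\mathcal C\otimes\mathrm{End}(V)$ which are representations of $Y$ and stabilise $Q$. These conditions are closed, which proves Corollary 4.

\section{Subgroups which do not lift: proof of Theorem 5}

Here $X=SL_2(K)$ and $\Gamma=SL_2(q)$. We write $L(j)$ for the irreducible module of high weight $j$, and $M^{[i]}$ for $M\circ\Fr^i$.

Suppose the image of a non-trivial representation of $\Gamma$ lies in a connected group of type $A_1$. For the values of $q$ in Theorem 5, the representation then lifts to a homomorphism $\Gamma\to SL_2(K)$, as $\Gamma$ has trivial Schur multiplier. This lift is conjugate to a power of $\Fr$. So it is enough to find $K\Gamma$-modules which are not restrictions of $X$-modules.

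\medskip

{\it Proof of (i):}

Let $p=3$, $q=3^a$ and $E_i=L(1)^{[i]}$. Consider irreducible modules with $3$-adic digits $(\lambda_i)$ and $(\mu_i)$. For $X$, they have a non-split extension if and only if, for some $k$,
\begin{equation}\label{ext}\lambda_k+\mu_k=1,\qquad\lambda_{k+1}=\mu_{k+1}\pm1,\qquad\lambda_i=\mu_i\ \text{ for }i\neq k,k+1;\end{equation}
see \cite{cline}. For $\Gamma$ the same holds with indices modulo $a$ \cite[4.5]{ajl}.

For $i$ modulo $a$, define irreducible $K\Gamma$-modules
\[A_i=E_i\otimes E_{i+1},\qquad B_i=E_i\otimes E_{i+2}.\]
These $2a$ modules are distinct, and we arrange them in the cycle $\dots,A_i,B_i,A_{i+1},\dots$. By (\ref{ext}), both $\Ext^1_\Gamma(B_i,A_i)$ and $\Ext^1_\Gamma(B_i,A_{i+1})$ are non-zero. Choose an extension
\[0\to\bigoplus A_i\to M\to\bigoplus B_i\to0\]
whose class has a non-zero component in each of these groups. Then $M$ has dimension $8a$ and no repeated composition factor. The centre of $\Gamma$ acts trivially, so the image of $\Gamma$ is $PSL_2(q)$.

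Suppose that $M$ is the restriction of an $X$-module. Let $L=\bigotimes_jL(\lambda_j)^{[j]}$ be an $X$-composition factor. Its restriction to $\Gamma$ is $\bigotimes_{i\bmod a}N_i^{[i]}$, where $N_i=\bigotimes_{j\equiv i}L(\lambda_j)$. Put $m_i=\sum_{j\equiv i}\lambda_j$. If some $m_i\geq3$, then $N_i$ has a tensor factor $L(1)^{\otimes3}$, $L(1)\otimes L(2)$ or $L(2)\otimes L(2)$. Each of these has a repeated composition factor, which $M$ does not. So every $m_i\leq2$, and the irreducible module $\bigotimes L(m_i)^{[i]}$ is one of the $A_i$ or $B_i$. It follows that $L=E_j\otimes E_{j'}$ for some integers $j$ and $j'$, and that $L$ is irreducible for $\Gamma$. So the composition factors of $M$ for $X$ and for $\Gamma$ can be identified. Call $j+j'$ the \emph{level} of $L$.

Order the composition factors by writing $L\leq L'$ if every $X$-submodule with $L'$ as a composition factor also has $L$ as one. As $X$-submodules are $\Gamma$-submodules, our choice of $M$ gives
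\begin{equation}\label{zigzag}A_i<B_i\qquad\text{and}\qquad A_{i+1}<B_i\qquad\text{for all }i.\end{equation}
If one factor covers another in this order, then $M$ has a non-split subquotient with these two factors. By (\ref{ext}), one is then obtained from the other by increasing one of the exponents $j,j'$ by $1$. Since $a\geq6$, the two factors are neighbours in the cycle, and the later one has level greater by $1$.

The level cannot increase all the way round the cycle. So there is a pair of neighbours neither of which covers the other. They are comparable by (\ref{zigzag}), so they are joined by a chain of covers, and this chain must go round the cycle the other way. It then passes monotonically through some $A_j,B_j,A_{j+1}$, contradicting (\ref{zigzag}).

\medskip

{\it Proof of (ii):}

Let $q=p\geq5$. It is well known that $H^1(\Gamma,L(p-3))\neq0$. This gives a non-semisimple module of dimension $p-1$ for $PSL_2(p)$. On the other hand, every $X$-module of dimension $p-1$ is semisimple \cite{jan97}. Its irreducible summands are modules $\bigotimes_jL(\lambda_j)^{[j]}$ with $\sum\lambda_j<p$. On $\Gamma$ such a summand agrees with $\bigotimes_jL(\lambda_j)$, which is a direct sum of restricted irreducible modules. So the restriction to $\Gamma$ is semisimple, and our module does not extend. This proves Theorem 5.

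\begin{thebibliography}{99}
\bibitem{ajl} H. H. Andersen, J. J\o rgensen and P. Landrock, The projective indecomposable modules of $SL(2,p^n)$, \emph{Proc. London Math. Soc.} 46 (1983), 38--52.
\bibitem{av} G. S. Avrunin, Generic cohomology for twisted groups, \emph{Trans. Amer. Math. Soc.} 268 (1981), 247--253.
\bibitem{bt} A. Borel and J. Tits, Compl\'ements \`a l'article ``Groupes r\'eductifs'', \emph{Publ. Math. IH\'ES} 41 (1972), 253--276.
\bibitem{bk} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.
\bibitem{cline} E. Cline, $\Ext^1$ for $SL_2$, \emph{Comm. Algebra} 7 (1979), 107--111.
\bibitem{cpsk} E. Cline, B. Parshall, L. Scott and W. van der Kallen, Rational and generic cohomology, \emph{Invent. Math.} 39 (1977), 143--163.
\bibitem{dem} M. Demazure, Automorphismes et d\'eformations des vari\'et\'es de Borel, \emph{Invent. Math.} 39 (1977), 179--186.
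\bibitem{gls} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.
\bibitem{jan97} J. C. Jantzen, Low-dimensional representations of reductive groups are semisimple, in \emph{Algebraic groups and Lie groups}, Cambridge Univ. Press, 1997, 255--266.
\bibitem{jantz} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem{lp} M. J. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} 24 (2011), 1105--1158.
\bibitem{ls98} M. W. Liebeck and G. M. Seitz, On the subgroup structure of exceptional groups of Lie type, \emph{Trans. Amer. Math. Soc.} 350 (1998), 3409--3482.
\bibitem{ls03} M. W. Liebeck and G. M. Seitz, Variations on a theme of Steinberg, \emph{J. Algebra} 260 (2003), 261--297.
\bibitem{ln} Z. Lin and D. K. Nakano, Complexity for modules over finite Chevalley groups and classical Lie algebras, \emph{Invent. Math.} 138 (1999), 85--101.
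\bibitem{lst} A. J. Litterick, D. I. Stewart and A. R. Thomas, Complete reducibility and subgroups of exceptional algebraic groups, arXiv:2209.11310.
\bibitem{lt} A. J. Litterick and A. R. Thomas, Complete reducibility in good characteristic, \emph{Trans. Amer. Math. Soc.} 370 (2018), 5279--5340.
\bibitem{pss} B. J. Parshall, L. L. Scott and D. I. Stewart, Shifted generic cohomology, \emph{Compos. Math.} 149 (2013), 1765--1788.
\bibitem{sete} G. M. Seitz and D. M. Testerman, Extending morphisms from finite to algebraic groups, \emph{J. Algebra} 131 (1990), 559--574.
\bibitem{serre} J-P. Serre, Compl\`ete r\'eductibilit\'e, \emph{Ast\'erisque} 299 (2005), 195--217.
\bibitem{st63} R. Steinberg, Representations of algebraic groups, \emph{Nagoya Math. J.} 22 (1963), 33--56.
\bibitem{st68} R. Steinberg, Endomorphisms of linear algebraic groups, \emph{Mem. Amer. Math. Soc.} 80 (1968).
\bibitem{stewart} D. I. Stewart, The reductive subgroups of $G_2$, \emph{J. Group Theory} 13 (2010), 117--130.
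\end{thebibliography}

\end{document}
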